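\documentclass[reqno]{amsart}
\usepackage{amsmath, amssymb, amscd}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{Def}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\id}{\mathrm{id}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\tB}{\widetilde{\mathcal{B}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\tR}{\widetilde{R}}
\newcommand{\EE}{\mathbb{E}}

\title{The quantum $PGL(n,\mathbb{R})$ group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
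In this paper we construct, for all $n\geq 2$ and $0<q<1$, a locally compact
quantum group which quantizes $PGL(n,\mathbb{R})$. For odd $n$ this is the group
$SL(n,\mathbb{R})$. It is a closed subgroup of a twist of the quantum
$PGL(n,\mathbb{C})$ group, and its group von Neumann algebra is Morita equivalent
to De Commer's coideal quantization of the group algebra, which has no
comultiplication of its own. The construction rests on the determination of the
von Neumann algebra of the quantum symmetric space $PO(n)\backslash PU(n)$.
\end{abstract}

\maketitle

\section{Introduction.}

The Askey-Wilson function transform of Koelink and Stokman \cite{KS} originates
from spherical harmonic analysis on the quantum $SU(1,1)$ group \cite{KSR}. Its
authors regarded it as the first case of a theory in arbitrary rank. Natural
kernels for such a theory have long been available \cite{Ch}, \cite{St1},
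\cite{St2}, but the groups have not. Stokman pointed out in \cite{St1} that,
without an understanding of non-compact semisimple quantum groups, it is hard to
decide which $q$-analogues of the Harish-Chandra transform belong to harmonic
analysis.

The difficulty is analytic. Woronowicz \cite{W} showed that already for $SU(1,1)$
the algebraic comultiplication cannot be defined on the level of Hilbert space
operators. Korogodsky \cite{Ko} proposed passing to the normalizer of $SU(1,1)$
in $SL(2,\mathbb{C})$. Koelink and Kustermans \cite{KK} quantized this normalizer
as a locally compact quantum group in the sense of Kustermans and Vaes \cite{KV},
using special functions, and De Commer \cite{DC1} recovered their group from an
action on the quantum projective plane. Complex semisimple groups are quantized by
Drinfeld doubles \cite{PW}, \cite{VY}. Real groups of higher rank can be deformed
by twisting the classical group with a cocycle \cite{Ka}, \cite{BGNT}, but such
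deformations are not of Drinfeld-Jimbo type. For the Drinfeld-Jimbo deformation
with real $q$, the strongest result known to us is De Commer's quantization
\cite{DC5} of the group algebra of an arbitrary real form, see also \cite{DD}. It
is a coideal in the group algebra of the complex quantum group, so it is not a
quantum group. Apart from $SU(1,1)$, we know of no non-compact, non-complex simple
Lie group for which this deformation has been realized as a locally compact
quantum group.

Our main result is that such a quantum group exists for $PGL(n,\mathbb{R})$, for
every $n\geq 2$. We twist the quantum $PGL(n,\mathbb{C})$ group, without changing
its tensor category of representations, in such a way that De Commer's coideal
turns into a closed quantum subgroup. This gives non-compact simple quantum groups
of every real rank, with comultiplication, antipode and Haar weights. The case
$n=2$ is the normalizer of $SU(1,1)$ modulo its centre.

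The following classical picture motivates the proof, but is not used in it. By
Foth and Lu \cite{FL}, the symplectic leaves of a compact symmetric space
correspond, up to the torus action, to the orbits of the non-compact real form on
the complex flag manifold. The group $SU(1,1)$ has two open orbits, which its
normalizer joins. The group $PGL(n,\mathbb{R})$ has just one. So one expects the
von Neumann algebra of the quantum symmetric space to be a family of type I factors
over a single torus orbit. We prove this by a reduction to rank one. A crossed
product by a suitable subtorus is then a type I factor.

De Commer \cite{DC2} showed how an action on a type I factor produces a new quantum
group, and this is the mechanism of \cite{DC1}. For $n\geq 3$ the compact quantum
group has no natural action on our factor. We observe that the group algebra of the
\emph{complex} quantum group does coact on it. We twist by this coaction, and we
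obtain the real form as the first leg of the twisted $R$-matrix. The idea of
taking legs of an $R$-matrix goes back to Radford \cite{Ra}. The analytic input is
De Commer's theorem \cite{DC3}, \cite{DC4} that twisting preserves the existence of
Haar weights.

The sense in which the new group quantizes $PGL(n,\mathbb{R})$ is made precise in
theorem \ref{main}. We do not describe it by unbounded generators and relations,
and we do not compute its Plancherel measure.

The paper is arranged as follows. In \S 2 we introduce the quantum symmetric space,
and in \S 3 the complex quantum group and De Commer's coideal. The main result is
stated in \S 4. In \S 5--\S 7 we determine the von Neumann algebra of the symmetric
space. The twist is constructed in \S 8, and the real form is identified in \S 9.

{\it Notations and conventions:}
We fix $0<q<1$ and $n\geq 2$, and we put $m=\lfloor (n-1)/2\rfloor$ and
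$[2]=q+q^{-1}$. Tensor products of von Neumann algebras are spatial, a prime on an
algebra denotes the commutant, and subscripts on operators refer to tensor legs.
We write $\Rep\,\cA$ for the category of normal unital representations of a von
Neumann algebra $\cA$. Basic facts on $U_q(n)$ can be found in \cite{KSc}.

\section{The quantum symmetric space.}

Let $V=\mathbb{C}^n$, with orthonormal basis $e_1,\ldots,e_n$. Define $c$ on
$V\otimes V$ by
\begin{equation}\label{c}
c(e_i\otimes e_j)=
\begin{cases}
e_j\otimes e_i, & i<j,\\
q\,e_i\otimes e_i, & i=j,\\
e_j\otimes e_i+(q-q^{-1})e_i\otimes e_j, & i>j.
\end{cases}
\end{equation}
Let $u=(u_{ij})$ be the fundamental unitary matrix of $U_q(n)$, in the convention in
which $c$ intertwines $u\otimes u$. The quantum determinant $\delta$ is a central
unitary. With $J=\mathrm{diag}(q^{-1},\ldots,q^{-n})$ and $\bar{u}=(u_{ij}^*)$ we
have
\begin{equation}\label{orth}
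u^tJ^2\bar{u}=J^2,\qquad \bar{u}J^{-2}u^t=J^{-2}.
\end{equation}
The $C^*$-algebra generated by the $u_{ij}$ is of type I \cite{So}.

The diagonal torus $T\subset U(n)$ acts on $L^\infty(U_q(n))$ by
$\rho_t(u_{ij})=u_{ij}t_j$ and by $\ell_t(u_{ij})=t_iu_{ij}$. Weights and
$T$-invariance always refer to $\rho$. Thus $u_{ij}$ has weight $\epsilon_j$, where
the $\epsilon_j$ form the standard orthonormal basis of $\mathbb{Z}^n$. The degree
of a weight is the sum of its coordinates. The part of $L^\infty(U_q(n))$ of degree
zero is $\cU=L^\infty(PU_q(n))$.

Following Noumi \cite{N}, we consider the quantum symmetric matrix
\[
X=u^tJu,\qquad x_{ij}=\sum_{k=1}^n q^{-k}u_{ki}u_{kj}.
\]
By \eqref{orth} its conjugate transpose satisfies
\begin{equation}\label{unitary}
XX^*=J^2,\qquad X^*J^{-2}X=1.
\end{equation}

\begin{Def}
Let $\cB\subset L^\infty(U_q(n))$ be the von Neumann algebra generated by the
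$x_{ij}$, and let $\cN=\cB\cap\cU$ be its part of degree zero.
\end{Def}

These are the algebras of bounded functions on the quantum symmetric spaces
$O(n)\backslash U(n)$ and $PO(n)\backslash PU(n)$. Since
$\Delta(x_{ij})=\sum_{a,b}x_{ab}\otimes u_{ai}u_{bj}$, we have
$\Delta(\cN)\subset\cN\otimes\cU$.

\section{The complex quantum group.}

Let $\widehat{\cU}=\prod_\pi\mathrm{End}(V_\pi)$, where $\pi$ runs over the
irreducible representations of $PU_q(n)$, with unitary matrices
$u^\pi\in\mathrm{End}(V_\pi)\otimes\cU$. Let $(\cM,\Delta)$ be the group von Neumann
algebra of the Drinfeld double of $PU_q(n)$, that is, of the quantum
$PGL(n,\mathbb{C})$ group. We use the following standard facts \cite{PW}, \cite{BV},
\cite{VY}. The pair $(\cM,\Delta)$ is a locally compact quantum group. The algebra
$\cM$ is generated by normal copies of $\cU$ and $\widehat{\cU}$, and $\Delta$
extends the comultiplication of $\cU$. The unitary
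$R=\bigl(\bigoplus_\pi u^\pi\bigr)^*\in\widehat{\cU}\otimes\cU$ satisfies
\begin{equation}\label{R}
(\Delta\otimes\id)R=R_{13}R_{23},\quad
(\id\otimes\Delta)R=R_{13}R_{12},\quad
R\,\Delta(x)R^*=\Delta^{op}(x)
\end{equation}
for $x\in\cM$.

For $t\in T$ let $\lambda_t=\bigoplus_\pi\pi(t)\in\widehat{\cU}$. Evaluating the last
leg of \eqref{R} at $t$ gives $\Delta(\lambda_t)=\lambda_t\otimes\lambda_t$, as well
as $\lambda_tx\lambda_t^*=\rho_t\ell_t^{-1}(x)$ for $x\in\cU$. Since
$(\rho_t\otimes\id)\Delta=(\id\otimes\ell_t)\Delta$, we obtain the first of the
identities
\begin{equation}\label{cov}
(\rho_t\otimes\mathrm{Ad}\,\lambda_t)\Delta(x)=\Delta(\rho_tx)\quad(x\in\cU),
\qquad (\id\otimes\rho_t)R=(\lambda_t^*\otimes1)R.
\end{equation}
The second is immediate from the definition of $R$. A group-like unitary in $\cU$ is
a one-dimensional representation of $PU_q(n)$, hence trivial. Consequently
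\begin{equation}\label{grouplike}
\lambda_t\in\cU\quad\Longrightarrow\quad t\text{ is a scalar matrix}.
\end{equation}

We fix a faithful normal representation $\cM\subset B(H)$ of infinite multiplicity.
The stabilizer coideal $\cI\subset\widehat{\cU}$ of $\cN$ is determined by
\begin{equation}\label{I}
\cI'=\{y\in B(H)\,\,|\,\,R(y\otimes1)R^*\in B(H)\otimes\cN\}.
\end{equation}
It quantizes the group algebra of $PO(n)$.

\begin{Def}
Let $\cC\subset\cM$ be the von Neumann algebra generated by $\cN$ and $\cI$.
\end{Def}

This is the quantized group von Neumann algebra of $PGL(n,\mathbb{R})$ in the sense of
De Commer \cite{DC5}, taken in adjoint form. Its two generating subalgebras play the
roles of the factors $AN$ and $K$ in the Iwasawa decomposition. It is a right coideal,
$\Delta(\cC)\subset\cC\otimes\cM$, and it inherits no comultiplication from $\cM$.

\section{The quantum $PGL(n,\mathbb{R})$ group.}

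We recall from \cite{DC3} that two von Neumann bialgebras are \emph{comonoidally
Morita equivalent} if they are the corners $\cE_{11}$ and $\cE_{22}$ of a von Neumann
algebra $\cE$, cut out by complementary projections $p_1,p_2$ of full central support,
and if their comultiplications extend to a normal coassociative $*$-homomorphism
$\Delta:\cE\to\cE\otimes\cE$ with $\Delta(p_i)=p_i\otimes p_i$. Their categories of
normal representations are then unitarily monoidally equivalent.

\begin{thm}\label{main}
There are locally compact quantum groups $(\cP,\Delta)$ and $(\cL,\Delta)$, with
$\cL\subset\cP$ and with the same comultiplication, having the following properties.
\begin{enumerate}
\item[{\bf (i)}] $(\cP,\Delta)$ is comonoidally Morita equivalent to $(\cM,\Delta)$.
\item[{\bf (ii)}] $\cL$ is Morita equivalent to $\cC$, compatibly with {\bf (i)}. That
is, there is an equivalence of $W^*$-categories $\Rep\,\cC\to\Rep\,\cL$ for which
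\[
\begin{CD}
\Rep\,\cM @>{\sim}>> \Rep\,\cP\\
@VVV @VVV\\
\Rep\,\cC @>{\sim}>> \Rep\,\cL
\end{CD}
\]
commutes up to natural unitary isomorphism, where the vertical arrows are
restrictions.
\item[{\bf (iii)}] $(\cL,\Delta)$ contains the group von Neumann algebra of
$\mathbb{T}^{\lfloor n/2\rfloor}\times\mathbb{Z}^m$, with its usual comultiplication.
\end{enumerate}
\end{thm}

\begin{Def}
The locally compact quantum group with group von Neumann algebra $(\cL,\Delta)$ is
called the quantum $PGL(n,\mathbb{R})$ group.
\end{Def}

By {\bf (i)} it is a closed subgroup of a twist of the quantum $PGL(n,\mathbb{C})$
group. By {\bf (ii)} its tempered representations are exactly the normal
representations of De Commer's algebra $\cC$, and restriction from the complex quantum
group is a tensor functor. The closed subgroup in {\bf (iii)} corresponds to the
fundamental Cartan subgroup $\mathbb{T}^{\lfloor n/2\rfloor}\times\mathbb{R}^m$ of
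$PGL(n,\mathbb{R})$, with its non-compact part discretized.

The proof depends on the following description of $\cN$. Let
\[
S=\{\mathrm{diag}(s_1,\ldots,s_m,1,\ldots,1)\}\subset T.
\]

\begin{prop}\label{structure}
The fixed point algebra $\cN^S$ is a type I factor, and the centre of $\cN$ contains
unitaries $z_1,\ldots,z_m$ with $\rho_s(z_i)=s_iz_i$ for $s\in S$. Hence
$\cN\cong\cN^S\otimes L^\infty(S)$, with $S$ acting by translations on the second
factor.
\end{prop}

\begin{rem}
For $n=2$ the torus $S$ is trivial and $\cN$ is the algebra of the quantum projective
plane. This is the starting point of De Commer's construction \cite{DC1} of the quantum
$SU(1,1)$ group. We do not carry out the comparison with the presentation in \cite{KK}.
\end{rem}

\section{Normal elements.}

For $1\leq j<n$ let $\alpha_j=\epsilon_j-\epsilon_{j+1}$, and let $SU_q(2)_j$ be the
corresponding quantum subgroup of $U_q(n)$. It acts by right translations on the von
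Neumann algebra $\tB$ generated by $\cB$ and $\delta$. An element which is invariant
under $T$ and under all $SU_q(2)_j$ is invariant under $U_q(n)$, so it is a scalar.
For $1\leq k<n$ put
\[
\omega_k=\epsilon_1+\cdots+\epsilon_k,\qquad
\omega_k'=\epsilon_{n-k+1}+\cdots+\epsilon_n,\qquad
\kappa_k=\omega_k-\omega_k'.
\]
The elements in the next lemma are the corner minors of $X$. Such elements are familiar
from the theory of reflection equation algebras, cf. \cite{DM}. We give a direct proof.

\begin{lem}\label{normal}
There is a non-zero polynomial $Z_k$ in the $x_{ij}$, of weight $\omega_k+\omega_k'$,
such that
\begin{equation}\label{qcomm}
Z_kb=q^{(\kappa_k,\mu)}bZ_k,\qquad Z_k^*b=q^{(\kappa_k,\mu)}bZ_k^*
\end{equation}
for all $b\in\tB$ of weight $\mu$. Under $SU_q(2)_j$ the element $Z_k$ is invariant if
$j\notin\{k,n-k\}$. It has spin $\frac12$ if $j$ equals exactly one of $k$ and $n-k$,
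and it has only components of spin $0$ and $1$ if $j=k=n-k$.
\end{lem}

\begin{proof}
Let $c_{W,W'}$ be the braidings of tensor powers of $V$ obtained from $c$. For weight
vectors $w,w'$ of weights $\mu,\mu'$, the vector $c_{W,W'}(w\otimes w')$ equals
$q^{(\mu,\mu')}w'\otimes w$ plus correction terms in which $w$ is raised and $w'$ is
lowered. The corrections vanish if $w$ is a highest weight vector, and also if $w'$ is
a lowest weight vector.

Define functionals $J_k$ on $V^{\otimes k}\otimes V^{\otimes k}$ by
$J_1(e_a\otimes e_b)=q^{-a}\delta_{ab}$ and
\[
J_{k+1}=(J_k\otimes J_1)\circ
\bigl(1_{V^{\otimes k}}\otimes c_{V,V^{\otimes k}}\otimes 1_V\bigr).
\]
We claim that, with $W=V^{\otimes k}$ and $W'=V\otimes V$,
\begin{equation}\label{RE}
(J_1\otimes J_k)\circ(c_{W,W'}\otimes1)=(J_k\otimes J_1)\circ(1\otimes c_{W',W})
\end{equation}
on $W\otimes W'\otimes W$.

For $k=1$ this says that $c$ is symmetric with respect to the bilinear form $J_2$. By
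\eqref{c}, the space $V\otimes V$ is the $J_2$-orthogonal sum of the span of the
$e_a\otimes e_a$ and of the planes spanned by $e_a\otimes e_b,e_b\otimes e_a$
($a<b$). On the first subspace $c$ is a scalar. On each plane $J_2$ is a multiple of
the standard form, and $c$ has a symmetric matrix. This proves \eqref{RE} for $k=1$.

For the induction step, consider both sides of \eqref{RE} for $k+1$ on
$W\otimes V\otimes W'\otimes W\otimes V$. The left hand side moves the left $V$ over
$W'\otimes W$, then moves the left $W$ over $W'$, and then contracts. By \eqref{RE}
for $k$, the second move may be replaced by moving $W'$ over the right $W$. By the
braid relation we may then first move $W'$ over the right $W$, and afterwards move the
left $V$ over $W$ and over $W'$. By \eqref{RE} for $k=1$, the last crossing may be
replaced by moving $W'$ over the right $V$. The result is the right hand side.

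Let $\xi_k$ and $\eta_k$ be a highest and a lowest weight vector of the $q$-exterior
power $\Lambda_q^kV\subset V^{\otimes k}$, with real coefficients. Their weights are
$\omega_k$ and $\omega_k'$. We define $Z_k$ as the matrix coefficient
\[
Z_k=J_k\bigl(u^{\otimes 2k}(\xi_k\otimes\eta_k)\bigr).
\]
Since $J_k$ is $J_1^{\otimes k}$ composed with an intertwiner, $Z_k$ is a polynomial in
the $x_{ij}$. The statements on its weight and its spins follow from the corresponding
properties of $\xi_k$ and $\eta_k$.

In computing $J_k(\xi_k\otimes\xi_k)$, each correction term raises the total weight of
the left strands and lowers that of the right strands. The final contraction requires
these weights to be equal, so no correction contributes. Hence
$J_k(\xi_k\otimes\xi_k)$ is a sum of squares with positive coefficients, and is
non-zero. Since $\xi_k\otimes\eta_k$ generates
$\Lambda_q^kV\otimes\Lambda_q^kV$, it follows that $Z_k\neq0$.

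Now take the matrix coefficients of both sides of \eqref{RE} at the vector
$\xi_k\otimes e_i\otimes e_j\otimes\eta_k$. With $\mu=\epsilon_i+\epsilon_j$ we get
$q^{(\omega_k,\mu)}x_{ij}Z_k=q^{(\omega_k',\mu)}Z_kx_{ij}$. In matrix form this is
$Z_kX=\Theta X\Theta Z_k$ with $\Theta=\mathrm{diag}(q^{(\kappa_k,\epsilon_i)})$.
Therefore $Z_kX^{-1}=\Theta^{-1}X^{-1}\Theta^{-1}Z_k$, which by \eqref{unitary} is the
first relation \eqref{qcomm} for $b=x_{ij}^*$. The relation is trivial for
$b=\delta^{\pm1}$. It extends to all weight vectors in $\tB$ by weak density and
averaging over $T$. The second relation follows by taking adjoints.
\end{proof}

\section{The rank one case.}

In this section $SU_q(2)$ acts on a von Neumann algebra $\cA$. The quantized enveloping
algebra then acts on the weakly dense $*$-subalgebra of finite vectors. An element $b$
has weight $2l$ if $K(b)=q^{2l}b$, or more generally if it transforms accordingly under
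the circle subgroup. In the conventions dictated by \eqref{c} we have
$[E,F]=(K-K^{-1})/(q-q^{-1})$ and
\begin{gather*}
E(ab)=E(a)K(b)+aE(b),\qquad F(ab)=F(a)b+K^{-1}(a)F(b),\\
E(b)^*=-F(b^*).
\end{gather*}
Let $\EE$ be the faithful normal conditional expectation onto the invariant elements.

We assume that only even weights occur in $\cA$. We also assume that $A\in\cA$ is a
self-adjoint element of weight zero, having only components of spin $0$ and $1$, such
that
\begin{equation}\label{hyp}
Ab=q^{2l}bA\qquad\text{for all $b\in\cA$ of weight $2l$}.
\end{equation}
Put $A_0=\EE(A)$ and $Y=E(A)$. Then $E(Y)=0$, $Y^*=-F(A)$ and
$E(Y^*)=-[2](A-A_0)$. Applying $E$ and $F$ to \eqref{hyp} gives
\begin{equation}\label{inner}
(q^2-1)E(b)A=[b,Y],\qquad q^{2l}(1-q^{-2})F(b)A=[b,Y^*]
\end{equation}
for finite vectors $b$ of weight $2l$. Invariant elements commute with $A$ by
\eqref{hyp}. Hence they commute with the submodule generated by $A$, which contains
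$Y$, $Y^*$ and $A_0$.

The self-adjoint element $D=YY^*-[2]A_0A+q^{-1}A^2$ has weight zero, and
\[
E(D)=-[2]Y(A-A_0)-[2]A_0Y+q^{-1}(1+q^2)YA=0.
\]
So $D$ is invariant. The first formula \eqref{inner} for $b=Y^*$ now gives
\begin{equation}\label{podles}
YY^*=g(A),\qquad Y^*Y=g(q^2A),\qquad g(a)=D+[2]A_0a-q^{-1}a^2.
\end{equation}
These are the relations of the quantum spheres of Podle\'s \cite{P}, with $A_0$ and $D$
as parameters.

\begin{lem}\label{kernel}
The projection $z$ onto the kernel of $A$ is invariant.
\end{lem}

\begin{proof}
By \eqref{hyp}, $z$ is central. For a polynomial $\psi$ we have
$E(\psi(A))=(\nabla\psi)(A)Y$, where
$(\nabla\psi)(a)=\bigl(\psi(a)-\psi(q^{-2}a)\bigr)/(1-q^{-2})a$. Applying
$\EE\circ E=0$ to $\psi(A)Y^*$ yields
\begin{equation}\label{moment}
q^{-2}\,\EE\bigl((\nabla\psi)(A)\,g(A)\bigr)=[2]\,\EE\bigl(\psi(A)(A-A_0)\bigr).
\end{equation}
Choose $C>q^{-2}\|A\|$ and put $\phi_N(a)=(1-a^2/C^2)^N$. Then $\phi_N(A)$ and
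$\phi_N(q^{-2}A)$ tend strongly to $z$ as $N\to\infty$.

First take $\psi(a)=(1-q^2)\sum_{j\geq0}q^{2j}a\,\phi_N(q^{2j+2}a)$. Then
$\nabla\psi=\phi_N$, while $\psi(A)$ tends boundedly to $0$. So \eqref{moment} gives
$\EE(zYY^*)=0$. Hence $zD=zYY^*=0$.

Next take $\psi=\phi_N$, and multiply \eqref{moment} by the invariant element $A_0z_D$,
where $z_D\geq z$ is the kernel projection of $D$. Since
$g(A)z_D=A([2]A_0-q^{-1}A)z_D$, the left hand side tends to zero. So
$\EE(zA_0^2)=0$, and $zA_0=0$.

Conversely, on the common kernel of $A_0$ and $D$ we have $0\leq YY^*=-q^{-1}A^2$, so
that $A=0$ there. Thus $z$ is the projection onto this common kernel, which is
invariant.
\end{proof}

\begin{lem}\label{central}
Suppose that $A$ is injective, and let $e_\pm$ be its spectral projections for the two
half-lines. Then every central element of $\cA$ of weight zero has the form
$p_+e_++p_-e_-$ with $p_\pm$ invariant.
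\end{lem}

\begin{proof}
The projections $e_\pm$ are central by \eqref{hyp}. Let $\cA_1$ be the commutant of
$\{A_0,D\}$ in $\cA$. It is stable under the action, and it contains $A$, $Y$, the
invariants and the centre of $\cA$. We let $\cA$ act on a Hilbert space $\mathfrak{H}$.

\emph{Step 1.} Let $f$ be the projection onto $\ker Y^*$, and let $\mathfrak{H}_k$ be
the closure of $Y^kf\mathfrak{H}$. By \eqref{podles} the $\mathfrak{H}_k$ are mutually
orthogonal, and their sum is stable under $A$, $Y$ and $Y^*$. Suppose that its
orthogonal complement is non-zero, and let $a>0$ be the norm of $A$ there. Since
$AY^*=q^{-2}Y^*A$, the operator $Y^*$ kills the non-zero spectral subspace $|A|>q^2a$
of the complement. This contradicts $\ker Y^*=\mathfrak{H}_0$. Therefore
$\mathfrak{H}=\bigoplus_{k\geq0}\mathfrak{H}_k$. In particular, an element which
commutes with $Y$ is determined by its restriction to $\mathfrak{H}_0$.

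On $\mathfrak{H}_0$ we have $g(A)=0$ and $g(q^2A)\geq0$. As $g$ is a concave quadratic,
$A$ must there be the root of $g$ of largest modulus among those having the sign of
$A$. This root $\lambda$ is a Borel function of $A_0$, $D$ and $e_\pm$, so it is central
in $\cA_1$. We have $A=q^{2k}\lambda$ on $\mathfrak{H}_k$, and $\lambda$ is injective.
Consequently an element of $\cA_1$ of weight $2l\geq0$ maps $\mathfrak{H}_0$ into
$\mathfrak{H}_l$.

By \eqref{podles} the polar decomposition of $Y^kf$ is $s_kG_k^{1/2}$, where
$G_k=\prod_{i=1}^kg(q^{2i}\lambda)$ is central in $\cA_1$. For $y_0\in f\cA_1f$, the
element $y=\sum_ks_ky_0s_k^*\in\cA_1$ therefore satisfies $yY^kf=Y^ky_0$ for all $k$.
The same holds for $y^*$ and $y_0^*$. So $y$ commutes with $A$, $Y$ and $Y^*$.

\emph{Step 2.} Let $\cA_2\subset\cA_1$ be the von Neumann algebra generated by $A$, $Y$
and the invariants. We claim that $\cA_2=\cA_1$. As $\cA_2$ is stable under the action,
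it suffices to show that it contains every highest weight vector $w\in\cA_1$. Let $2l$
be the weight of $w$. By \eqref{inner}, $w$ commutes with $Y$.

Choose a strictly positive bounded Borel function $\gamma$ of $A_0$ and $D$ such that
$\gamma G_l^{-1/2}$ is bounded, where $G_l^{-1/2}$ is read as $0$ on the kernel of $G_l$.
Put $y_0=\gamma G_l^{-1/2}s_l^*wf$, and let $y$ be as in step 1. Since $wf$ maps into
$\mathfrak{H}_l$, we have $\gamma wf=Y^ly_0=yY^lf$. Hence $\gamma w=yY^l$.

The element $Y^l$ is also a highest weight vector of weight $2l$. Since $y$ commutes with
$Y^*$ and $A$ is injective, the second formula \eqref{inner} shows inductively that
\[
F^j(\gamma w)=y\,F^j(Y^l),\qquad j\geq0.
\]
Let $v_0=Y^l,v_1,\ldots,v_{2l}$ be the images of an orthonormal weight basis of the
spin $l$ module under a module map. We have just shown that the $yv_j$ transform in the
same way as the $v_j$. So both $\sigma=\sum_jv_jv_j^*$ and
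$y\sigma=\sum_j(yv_j)v_j^*$ are invariant. Hence
$w\gamma\sigma=Y^l(y\sigma)\in\cA_2$. The element $\sigma$ commutes with $Y$, $y$ and
$\gamma$, and it dominates $Y^lY^{*l}$. So $w$ is the strong limit of
$w\gamma\sigma(\gamma\sigma+\varepsilon)^{-1}\in\cA_2$ as $\varepsilon\downarrow0$. This
proves the claim.

\emph{Step 3.} By the claim and \eqref{podles}, $\cA_1$ is the weakly closed span of the
elements $xY^jA^kY^{*l}$ with $x$ invariant. We have $fY=0$ and $Af=\lambda f$. So
$f\cA_1f$ consists of the elements $(p_+e_++p_-e_-)f$ with $p_\pm$ invariant. If $p$ is
central of weight zero, then $pf$ has this form. Both $p$ and $p_+e_++p_-e_-$ commute
with $Y$, so they are equal.
\end{proof}

\section{The centre of $\cN$.}

In this section we prove proposition \ref{structure}. For $k\neq n/2$ we put
$A_k=Z_k^*Z_k$. For $k=n/2$ we let $A_k$ be the real or the imaginary part of
$Z_k\delta^*$, chosen to be non-zero. In both cases $A_k$ is self-adjoint and of weight
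zero.

Let $\cA_j\subset\tB$ be the fixed point algebra of $\ker\alpha_j\subset T$. It is
generated by the elements with weights in $\mathbb{Z}\alpha_j$, and $SU_q(2)_j$ acts on
it. If $j\in\{k,n-k\}$, then $(\kappa_k,\alpha_j)$ equals $1$ for $k\neq n/2$ and $2$
for $k=n/2$. So lemma \ref{normal} shows that $A_k\in\cA_j$ satisfies the assumptions of
\S 6. For the other values of $j$, $A_k$ is invariant under $SU_q(2)_j$.

\begin{lem}\label{phase}
The operators $A_k$ and $Z_k$ are injective, and $Z_k$ is normal. The phase $\zeta_k$ of
$Z_k$ is a unitary in $\cB$ of weight $\omega_k+\omega_k'$, and it is central in $\tB$.
\end{lem}

\begin{proof}
By lemma \ref{kernel}, the kernel projection of $A_k$ is invariant under $T$ and under
all $SU_q(2)_j$. So it is a scalar, and it vanishes because $A_k\neq0$. Since
$(\kappa_k,\omega_k+\omega_k')=0$, \eqref{qcomm} shows that $Z_k$ is normal. Hence
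$\ker Z_k\subset\ker A_k=0$. By \eqref{qcomm} again,
$|Z_k|b=q^{(\kappa_k,\mu)}b|Z_k|$ for $b$ of weight $\mu$. Comparison with the relation
for $Z_k$ gives $\zeta_kb=b\zeta_k$.
\end{proof}

\begin{lem}\label{ergodic}
Every $T$-invariant central element of $\cN$ is a scalar.
\end{lem}

\begin{proof}
We have $x_{ij}\zeta_1^*\in\cN$. So $\tB$ is generated by $\cN$ and the central
unitaries $\zeta_1$ and $\delta$, and the centre of $\cN$ lies in the centre of $\tB$.
Let $\mathcal{Z}$ be the algebra of $T$-invariant central elements of $\tB$. For
$j\neq n/2$ we have $A_j\geq0$, so lemma \ref{central} shows that the elements of
$\mathcal{Z}$ are invariant under $SU_q(2)_j$. For odd $n$ this completes the proof.

Let $n=2r$, and let $e_\pm\in\mathcal{Z}$ be the spectral projections of $A_r$ for the
two half-lines. We show that $\mathcal{Z}=\mathbb{C}e_++\mathbb{C}e_-$. In the rest of
the proof, the word invariant refers to the action $\mathfrak{a}$ of $SU_q(2)_r$ on
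$\tB$.

Let $p\in\mathcal{Z}$ be a non-zero projection with $p\leq e_+$. The set of $x\in\tB$
with $(p\otimes1)\mathfrak{a}(x)=0$ is a weakly closed two-sided ideal. Let $z$ be its
unit, a central projection. Coassociativity gives $\mathfrak{a}(z)\leq z\otimes1$. Both
sides have the same image under the faithful map $\EE\otimes h$, where $h$ is the Haar
state, so they are equal. Thus $z$ is the largest invariant projection orthogonal to
$p$. This description shows that $z$ is fixed by $T$. Hence $z\in\mathcal{Z}$, so $z$ is
also fixed by all $SU_q(2)_j$ with $j\neq r$. It is therefore a scalar, and $z=0$.

By lemma \ref{central} we have $p=p_+e_+$ with $p_+$ invariant. The spectral projection
$z'$ of $p_+^*p_+$ for $\mathbb{R}\setminus\{1\}$ is invariant, and it satisfies
$z'e_+=e_+-p$. So it is orthogonal to $p$, and $z'\leq z=0$. We conclude that $p=e_+$.
The same argument applies to $e_-$.

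Finally let $t=\mathrm{diag}(-1,1,\ldots,1)$. The automorphism $\ell_t$ fixes every
$x_{ij}$ and maps $\delta$ to $-\delta$. So it fixes $\cN$ pointwise, and it interchanges
$e_+$ and $e_-$. Hence $\mathcal{Z}\cap\cN=\mathbb{C}$.
\end{proof}

\begin{proof}[Proof of proposition \ref{structure}]
Put $\zeta_0=1$. The central unitary $\zeta_k\zeta_{k-1}^*$ has weight
$\epsilon_k+\epsilon_{n+1-k}$. Therefore
\[
z_i=\zeta_i\zeta_{i-1}^*\bigl(\zeta_{m+1}\zeta_m^*\bigr)^*,\qquad 1\leq i\leq m,
\]
has degree zero and satisfies $\rho_s(z_i)=s_iz_i$ for $s\in S$. Any eigenvector of $S$
in $\cN$ is the product of a monomial in the $z_i^{\pm1}$ and an element of $\cN^S$. The
Haar state factorizes accordingly, so $\cN\cong\cN^S\otimes L^\infty(S)$.

Let $x\neq0$ be a central element of $\cN$ of weight $\mu$. It commutes with all $Z_k$,
so $(\kappa_k,\mu)=0$ for all $k$. This means that $\mu_i=\mu_{n+1-i}$. As $\mu$ also has
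degree zero, it is determined by $\mu_1,\ldots,\mu_m$. Hence a central element of $\cN$
which is fixed by $S$ is fixed by $T$. By lemma \ref{ergodic}, $\cN^S$ is a factor.

The algebra $\cN$ is the weak closure of a $C^*$-subalgebra of a type I $C^*$-algebra.
So $\cN$ is of type I, and so is its tensor factor $\cN^S$.
\end{proof}

\section{The twist of the complex quantum group.}

We use two results on locally compact quantum groups.

\begin{enumerate}
\item[{\bf (A)}] A von Neumann bialgebra which is comonoidally Morita equivalent to a
locally compact quantum group is itself a locally compact quantum group \cite{DC3},
\cite{DC4}.
\item[{\bf (B)}] Let $(\cP,\Delta)$ be a locally compact quantum group, and let
$\tR\in\cP\otimes\cP$ be a unitary satisfying the first two identities of \eqref{R}.
Then the von Neumann algebra generated by the slices $(\id\otimes\omega)\tR$,
$\omega\in\cP_*$, is a locally compact quantum group under $\Delta$.
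\end{enumerate}
Statement {\bf (B)} combines two facts. A bicharacter is invariant under the scaling
groups and under the unitary antipodes, acting on both legs \cite{MRW}. A von Neumann
subalgebra which is stable under the comultiplication, the scaling group and the unitary
antipode is a locally compact quantum group \cite[Prop. A.5]{BV}.

Let $\cQ=\cN\rtimes S$, with canonical unitaries $w_s$ ($s\in S$). By proposition
\ref{structure},
\[
\cQ=\cN^S\otimes B(L^2(S))
\]
is a type I factor. We write $\cQ=B(H_0)$. By \eqref{cov}, the formulas
\begin{equation}\label{beta}
\beta(x)=\Delta(x)\quad(x\in\cN),\qquad \beta(w_s)=w_s\otimes\lambda_s\quad(s\in S)
\end{equation}
define a covariant pair. Since $S$ is compact, it extends to a normal unital
$*$-homomorphism $\beta:\cQ\to\cQ\otimes\cM$. Checking on generators, we see that
$(\beta\otimes\id)\beta=(\id\otimes\Delta)\beta$.

We now apply the construction of \cite{DC2} to $\beta$. There are a Hilbert space $H_1$
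and a unitary $G:H_0\otimes H_1\to H_0\otimes H$ such that
\[
\beta(x)=G(x\otimes1)G^*,\qquad x\in\cQ.
\]
The algebra $(1\oplus G)^*\bigl(\cQ\otimes M_2(\cM)\bigr)(1\oplus G)$ contains
$\cQ\otimes1$. So it equals $\cQ\otimes\cE$ for a von Neumann algebra
$\cE\subset B(H\oplus H_1)$. Both corner projections of $\cE$ have full central support.
We have $\cE_{11}=\cM$ and $G\in\cQ\otimes\cE_{12}$, and we put $\cP=\cE_{22}$.

With $G^{(1)}=1$ and $G^{(2)}=G$, define $\Delta(x)$ for $x\in\cE_{ij}$ by
\[
1\otimes\Delta(x)=\bigl(G^{(i)}_{12}G^{(i)}_{13}\bigr)^*\,
(\id\otimes\Delta)\bigl(G^{(i)}(1\otimes x)G^{(j)*}\bigr)\,G^{(j)}_{12}G^{(j)}_{13}.
\]
The right hand side commutes with $\cQ$, because $G_{12}G_{13}$ implements
$(\id\otimes\Delta)\beta$. So $\Delta(x)\in\cE_{ij}\otimes\cE_{ij}$ is well defined. The
map $\Delta$ is a normal $*$-homomorphism which extends the comultiplication of $\cM$,
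and
\begin{equation}\label{DeltaG}
(\id\otimes\Delta)G=G_{12}G_{13}.
\end{equation}
It is coassociative, since $G$ and $\cQ\otimes\cM$ generate $\cQ\otimes\cE$. By
{\bf (A)}, $(\cP,\Delta)$ is a locally compact quantum group. This proves part
{\bf (i)} of theorem \ref{main}.

\begin{lem}\label{twistR}
There is a unitary $\tR\in\cP\otimes\cP$ such that
\begin{equation}\label{Rtilde}
G_{13}G_{12}\tR_{23}=R_{23}G_{12}G_{13}.
\end{equation}
It satisfies the first two identities of \eqref{R}.
\end{lem}

\begin{proof}
By the last identity of \eqref{R}, both $R_{23}G_{12}G_{13}$ and $G_{13}G_{12}$
implement $(\id\otimes\Delta^{op})\beta$. So $G_{12}^*G_{13}^*R_{23}G_{12}G_{13}$
commutes with $\cQ$, and this defines $\tR$. Applying $\Delta$ to the second leg of
\eqref{Rtilde}, and using \eqref{DeltaG}, gives
\begin{align*}
G_{14}G_{12}G_{13}\bigl(1\otimes(\Delta\otimes\id)\tR\bigr)
&=R_{24}R_{34}G_{12}G_{13}G_{14}\\
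&=R_{24}G_{12}G_{14}G_{13}\tR_{34}
=G_{14}G_{12}G_{13}\tR_{24}\tR_{34}.
\end{align*}
Applying $\Delta$ to the third leg gives
\begin{align*}
G_{13}G_{14}G_{12}\bigl(1\otimes(\id\otimes\Delta)\tR\bigr)
&=R_{24}R_{23}G_{12}G_{13}G_{14}\\
&=R_{24}G_{13}G_{12}G_{14}\tR_{23}
=G_{13}G_{14}G_{12}\tR_{24}\tR_{23}.\qedhere
\end{align*}
\end{proof}

We define $\cL\subset\cP$ to be the von Neumann algebra generated by the slices
$(\id\otimes\omega)\tR$. By {\bf (B)}, $(\cL,\Delta)$ is a locally compact quantum
group.

\section{Completion of the proof of theorem \ref{main}.}

It remains to identify $\cL$. We start with a property of the coaction $\beta$.

\begin{lem}\label{detect}
If $x\in\cQ$ and $\beta(x)\in\cQ\otimes\cU$, then $x\in\cN$.
\end{lem}

\begin{proof}
These $x$ form a von Neumann algebra which contains $\cN$. So it has the form
$\cN^S\otimes\cQ_1$ with $L^\infty(S)\subset\cQ_1\subset B(L^2(S))$. It is normalized by
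the $w_s$, because $\lambda_s$ normalizes $\cU$. Hence $\cQ_1'$ is a translation
invariant subalgebra of $L^\infty(S)$, and $\cQ_1'=L^\infty(S/S_1)$ for a closed subgroup
$S_1$. For $s\in S_1$ we get $w_s\in\cQ_1$, and therefore $\lambda_s\in\cU$. By
\eqref{grouplike} this forces $s=1$. So $\cQ_1=L^\infty(S)$.
\end{proof}

The assignment $y\mapsto\tilde{y}=G(1\otimes y)G^*$ identifies $B(H_1)$ with the
commutant of $\beta(\cQ)$ in $\cQ\otimes B(H)$.

\begin{prop}\label{commutant}
We have $y\in\cL'$ if and only if
\begin{equation}\label{y0}
\tilde{y}=R_{21}(1\otimes y_0)R_{21}^*\in\cN\otimes B(H)
\end{equation}
for some $y_0\in\cC'$. The correspondence $y_0\mapsto y$ is a $*$-isomorphism
$\cC'\to\cL'$.
\end{prop}

\begin{proof}
The operator $y$ lies in $\cL'$ if and only if $y\otimes1$ commutes with $\tR$. We have
$\tR_{23}=G_{12}^*\,G_{13}^*R_{23}\,G_{12}\,G_{13}$, and $y$ in the second leg commutes
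with $G_{13}$. So the condition reads
$G_{13}\tilde{y}_{12}G_{13}^*=R_{23}\tilde{y}_{12}R_{23}^*$. After interchanging the last
two legs, this is
\begin{equation}\label{equiv}
(\beta\otimes\id)\tilde{y}=R_{32}\,\tilde{y}_{13}\,R_{32}^*.
\end{equation}

Let $\tilde{y}\in\cQ\otimes B(H)$ be any solution of \eqref{equiv}. The right hand side
lies in $\cQ\otimes\cU\otimes B(H)$. By lemma \ref{detect}, applied to the slices of
$\tilde{y}$, we get $\tilde{y}\in\cN\otimes B(H)\subset\cU\otimes B(H)$. So we may replace
$\beta$ by $\Delta$ in \eqref{equiv}. Put $z=R_{21}^*\tilde{y}R_{21}$. Since
$(\Delta\otimes\id)R_{21}=R_{32}R_{31}$, equation \eqref{equiv} is equivalent to
$(\Delta\otimes\id)z=z_{13}$, that is, to $z=1\otimes y_0$ for some $y_0\in B(H)$. In view
of \eqref{I}, the solutions of \eqref{equiv} are therefore exactly the elements
\eqref{y0} with $y_0\in\cI'$.

We still have to decide which solutions commute with $\beta(\cQ)$. By \eqref{cov}, every
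element \eqref{y0} satisfies
\begin{equation}\label{Tinv}
(\rho_t\otimes\mathrm{Ad}\,\lambda_t)\tilde{y}=\tilde{y},\qquad t\in T.
\end{equation}
So it commutes with the $\beta(w_s)$. For $x\in\cN$ we have
$R_{21}^*\Delta(x)R_{21}=\Delta^{op}(x)$ by \eqref{R}. Hence $\tilde{y}$ commutes with
$\beta(\cN)$ if and only if $1\otimes y_0$ commutes with $\Delta^{op}(\cN)$. The second
legs of $\Delta^{op}(\cN)\subset\cU\otimes\cN$ generate $\cN$, so this means that
$y_0\in\cN'$. As $\cI'\cap\cN'=\cC'$, the proposition follows.
\end{proof}

Thus $\cC$ and $\cL$ have faithful normal representations, on $H$ and on $H_1$, with
isomorphic commutants. This gives an equivalence $\Rep\,\cC\to\Rep\,\cL$ which maps $H$ to
$H_1$. For $y_0\in\cM'$, formula \eqref{y0} reduces to $\tilde{y}=1\otimes y_0$. So the
isomorphism $\cC'\to\cL'$ extends the isomorphism $\cM'\to\cP'$ given by $\cE$. Every
normal representation of $\cM$ is contained in a multiple of $H$, and part {\bf (ii)} of
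theorem \ref{main} follows.

We turn to part {\bf (iii)}. The elements $t=q^{i\sum_k\sigma_k\kappa_k}$ with real
$\sigma_k$ form a torus $T_0$ of dimension $\lfloor n/2\rfloor$ in $T$ modulo scalars. For
such $t$ and for $\nu\in\mathbb{Z}^m$, put
\[
v=z_1^{\nu_1}\cdots z_m^{\nu_m}\prod_k|Z_k|^{i\sigma_k}\in\cN.
\]
By \eqref{qcomm}, $v$ implements $\rho_t$ on $\cN$. By lemma \ref{ergodic}, it is
determined by $(t,\nu)$ up to a scalar. The unitary $\beta(v)^*(v\otimes\lambda_t)$
commutes with $\beta(\cN)$ by \eqref{cov}. It commutes with the $\beta(w_s)$ because $v$ is
an eigenvector of $S$. So it equals $G(1\otimes g_{t,\nu})G^*$ for a unitary
$g_{t,\nu}\in\cP$, which is characterized by
\[
G(v\otimes g_{t,\nu})=(v\otimes\lambda_t)G.
\]
This formula shows that $(t,\nu)\mapsto g_{t,\nu}$ is a continuous homomorphism. Together
with \eqref{DeltaG}, it shows that $\Delta(g_{t,\nu})=g_{t,\nu}\otimes g_{t,\nu}$. By
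\eqref{Tinv} and proposition \ref{commutant}, $g_{t,\nu}$ commutes with $\cL'$, so it lies
in $\cL$.

If $g_{t,\nu}=1$, then $\Delta(v)=v\otimes\lambda_t$. So $t=1$ in $T_0$ by
\eqref{grouplike}, and then $v$ is a scalar and $\nu=0$. For $t=1$, the unitaries
$\Delta(v)^*(v\otimes1)\in\cN\otimes\cU$ are eigenvectors of $\id\otimes\rho_s$ ($s\in S$),
with different characters for different $\nu$. Hence $g_{t,\nu}$ tends weakly to zero as
$\nu\to\infty$, uniformly in $t$.

The $g_{t,\nu}$ generate a cocommutative locally compact quantum group by
\cite[Prop. A.5]{BV}. It is therefore the group von Neumann algebra of a locally compact
group $\Gamma$. We have shown that the resulting homomorphism
$T_0\times\mathbb{Z}^m\to\Gamma$ is continuous, injective and proper. Its image generates
the group von Neumann algebra of $\Gamma$, so it is an isomorphism. This proves part
{\bf (iii)}, and theorem \ref{main} is established.

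\begin{rem}
The proofs of {\bf (i)} and {\bf (ii)} use nothing about $\cN$ beyond proposition
\ref{structure}. They apply to every coideal of a $q$-deformed compact semisimple group
for which that proposition holds with some subtorus $S$. We expect this to cover suitable
groups with Lie algebras $\mathfrak{sl}(n,\mathbb{H})$, $\mathfrak{so}(n,1)$ and
$\mathfrak{e}_{6(-26)}$, but we have not proved it.
\end{rem}

\end{document}
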